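\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{alphtheorem}{Theorem}
\renewcommand{\thealphtheorem}{\Alph{alphtheorem}}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{question}{Question}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\X{\mathcal{X}}
\def\one{\mathbf{1}}
\def\KSh{\operatorname{KSh}}
\def\conv{\operatorname{conv}}
\def\ind{\operatorname{ind}}

\title{Every Translate of a Hamming Ball is Chromatically Recurrent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
K\v{r}\'{\i}\v{z} used the Lov\'asz--Kneser theorem to find a set of topological recurrence which is not a set of measurable recurrence. Griesmer found a set which is not a set of measurable recurrence although each of its translates is a set of Bohr recurrence. We show that each translate can even be a set of topological recurrence. The main step is that, in any finite product of abelian groups, every translate of the Hamming ball of radius $d$ generates a Cayley graph of chromatic number larger than $d/4$. The proof applies the $\Z_p$-index to closed walks whose length $p$ is a large prime unrelated to the group. The same method shows that P\'alv\"olgyi's Kneser-shift theorem needs no primality assumption, which answers his question. It also shows that a topological vector space is extremely amenable if and only if its dual is trivial, and that non-additive discrepancy is bounded independently of the ground set for every number of parts.
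\end{abstract}

\maketitle

\section{\bf Introduction}
\subsection{\bf Background and Motivations}
For a subset $S$ of an abelian group $G$, let $\chi(G,S)$ be the least number of colors in a coloring of $G$ such that $u$ and $v$ get different colors whenever $v-u\in S$. We put $\chi(G,S)=\infty$ if no finite number suffices. A set $S\subseteq\Z$ is called a set of
\begin{itemize}
\item {\it measurable recurrence} if, for every invertible measure preserving transformation $T$ of a probability space and every set $E$ with $\mu(E)>0$, some nonzero $s\in S$ satisfies $\mu(E\cap T^{-s}E)>0$;
\item {\it topological} (or {\it chromatic}) {\it recurrence} if $\chi(\Z,S\setminus\{0\})=\infty$;
\item {\it Bohr recurrence} if, for every $n$ and every $\alpha\in\T^n=(\R/\Z)^n$, the closure of the set $\{s\alpha:\; s\in S\setminus\{0\}\}$ contains $0$.
\end{itemize}
Each property implies the next one. Whether the last two are equivalent is the well-known question of Katznelson~\cite{Ka}. The first two were separated in 1987 by K\v{r}\'{\i}\v{z}, by means of Lov\'asz's solution~\cite{Lo} of Kneser's conjecture.

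\begin{alphtheorem}{\rm \cite{Kr}}\label{kriz}
Some set of topological recurrence is not a set of measurable recurrence.
\end{alphtheorem}

It is much more demanding to ask that all translates of a set be recurrent. For Bohr recurrence, this was achieved by Griesmer.

\begin{alphtheorem}{\rm \cite{Gr}}\label{griesmer}
There is a set $S\subseteq\Z$ which is not a set of measurable recurrence, while $S+m$ is a set of Bohr recurrence for every $m\in\Z$.
\end{alphtheorem}

His work leaves open whether ``Bohr'' can be replaced with ``topological'' in Theorem~\ref{griesmer}. If this were impossible, then a translate of his set would answer Katznelson's question in the negative.

Both constructions rest on Hamming balls. In a product $G=G_1\times\cdots\times G_n$ of abelian groups, the {\it Hamming ball} $B_d$ consists of the elements with at most $d$ nonzero coordinates. Write $\one=(1,\ldots,1)$. K\v{r}\'{\i}\v{z} needs the fact that $\chi(\Z_2^n,\one+B_d)$ is large when $d$ is large. Liu, Wu, Yang, and Zhang~\cite{LWYZ} recently proved a statement of this kind in $\Z_p^n$ for odd primes $p$. These results use a Borsuk--Ulam theorem for the cyclic group generated by the center of the ball. To treat all translates of a set of integers, one has to allow centers of composite and of infinite order, and for such cyclic groups the required Borsuk--Ulam theorem is not available. Concentration of measure is no substitute, since the constructions need $d=o(\sqrt n)$.

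The same restriction occurs in a recent theorem of P\'alv\"olgyi. The vertices of the {\it Kneser-shift graph} $\KSh_q(n,k)$ are the $(q-1)$-tuples of pairwise disjoint $k$-subsets of $[n]$. The tuples $(A_1,\ldots,A_{q-1})$ and $(A_2,\ldots,A_q)$ are adjacent if $A_1\cap A_q=\varnothing$. For $q=2$, this is the Kneser graph.

\begin{alphtheorem}{\rm (Kneser-shift theorem~\cite{Pa}).}\label{palv}
If $q$ is prime, then $\chi(\KSh_q(n,k))\to\infty$ as $n-qk\to\infty$.
\end{alphtheorem}

Directly after the statement, P\'alv\"olgyi raises the question of whether primality is necessary.

Our starting point is an idea of Alishahi~\cite{Al}. In order to study an $r$-uniform hypergraph, he lets $\Z_p$ act on $p$-tuples of vertex sets, where the prime $p$ is a free parameter rather than $r$ itself. The $\Z_p$-index then yields $p$ parts over which the colors are evenly spread. Counting over the parts gives a bound on the local chromatic number, and this bound can improve as $p$ grows. We apply this scheme with the $p$ positions of a closed walk as the parts, and with $p$ larger than the number of coordinates. Two other uses of an auxiliary prime should be credited. Sabok~\cite{Sa} approximates $\Z$ by $\Z_p$ to prove the extreme amenability of abelian $L_0$ groups. Frick and Sober\'on~\cite{FrSo} proposed to select consecutive parts of a $\Z_p$-symmetric configuration in the topological Tverberg problem. No result of these two papers is used here.

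\subsection{\bf Main Results}
For $I\subseteq[n]$, let $\Z^I$ be the set of vectors in $\Z^n$ that vanish outside $I$. In our first result, the bounds depend neither on $n$, nor on the groups, nor on the center of the ball.

\begin{theorem}\label{main}
Let $n$, $r$, and $\ell$ be positive integers.
\begin{itemize}
\item[{\rm (i)}] For every function $f:\Z^n\to\R^r$, there are $x\in\Z^n$ and $I\subseteq[n]$ with $|I|\leq 2\ell r$ such that
$$\bigcap_{t=1}^{\ell}\conv f\left(x+t\one+\Z^I\right)\neq\varnothing.$$
\item[{\rm (ii)}] If $G$ is a product of $n$ abelian groups, then for every $g\in G$ and every integer $d\geq0$,
$$\chi(G,g+B_d)\geq\left\lfloor \frac d4\right\rfloor+2.$$
\end{itemize}
\end{theorem}

This leads to a common strengthening of Theorem~\ref{kriz} and Theorem~\ref{griesmer}.

\begin{theorem}\label{translates}
There is a set $S\subseteq\Z$ which is not a set of measurable recurrence, while $S+m$ is a set of topological recurrence for every $m\in\Z$. Moreover, for any given $\delta<1/2$, the failure of measurable recurrence can be witnessed by a set of measure at least $\delta$.
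\end{theorem}

The next theorem answers P\'alv\"olgyi's question.

\begin{theorem}\label{shift}
For all integers $q\geq2$ and $r\geq1$, there is a constant $C=C(q,r)$ such that $\chi(\KSh_q(n,k))>r$ whenever $k\geq 1$ and $n\geq qk+C$.
\end{theorem}

Call a function $f:2^{[n]}\to\R$ {\it $1$-Lipschitz} if $|f(A)-f(B)|\leq|A\triangle B|$ for all $A,B\subseteq[n]$. Given $r$ such functions, one wants to split $[n]$ into $q$ parts on which each function takes nearly equal values. An error of $O(\sqrt{r\log(rq)})$ was obtained by Hollender, Manurangsi, Meka, and Suksompong~\cite{HMMS} for $q=2$, and by Dupr\'e la Tour and Fujii~\cite{DF} for prime powers $q$. For general $q$, we know of no earlier bound that is independent of $n$.

\begin{theorem}\label{discrepancy}
Let $q\geq2$ be an integer and let $f_1,\ldots,f_r:2^{[n]}\to\R$ be $1$-Lipschitz. There is a partition of $[n]$ into possibly empty sets $A_1,\ldots,A_q$ such that
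$$|f_j(A_a)-f_j(A_b)|\leq16(r+1)\qquad\mbox{for all } j\in[r]\mbox{ and } a,b\in[q].$$
\end{theorem}

This bound does not depend on $q$ either, but its dependence on $r$ is weaker than the one known for prime powers.

\begin{question}
Does Theorem~\ref{discrepancy} hold with an error of $o(r)$ when $q=6$?
\end{question}

\subsection{\bf Applications to Extreme Amenability}
A topological group is {\it extremely amenable} if each of its continuous actions on a nonempty compact Hausdorff space has a fixed point. Such a group has no nontrivial continuous character. A problem of Glasner~\cite{Gl} and Pestov~\cite{Pe}, closely related to Katznelson's question, asks whether the converse holds for abelian groups. The main known examples are the groups $L_0(\phi,H)$ of measurable maps into an abelian group $H$, where $\phi$ is a diffuse submeasure; see Glasner~\cite{Gl}, Farah and Solecki~\cite{FaSo}, and Sabok~\cite{Sa}.

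We do not settle this problem, or Katznelson's question, in general. We do settle it for topological vector spaces. For a neighborhood $V$ of $0$ in an abelian topological group, put
$$V^{\#}=\bigcup_{n\geq1}\left\{g_1+\cdots+g_n:\; jg_i\in V\mbox{ for all } i,j\in[n]\right\}.$$

\begin{theorem}\label{amenable}
Let $G$ be an abelian topological group. If $V^{\#}$ is dense in $G$ for every neighborhood $V$ of $0$, then $G$ is extremely amenable.
\end{theorem}
\begin{proof}
It suffices to show that $G$ acts trivially on every minimal compact $G$-space $Y$. Since $G$ is abelian, the fixed points of an element form a closed invariant set. Hence, if the action is nontrivial, some $g\in G$ has no fixed point. By Urysohn's lemma and compactness, there are an $r$ and a continuous map $\varphi:Y\to\R^r$ such that
\begin{equation}\label{moved}
\|\varphi(g\cdot y)-\varphi(y)\|\geq1\qquad\mbox{for all } y\in Y.
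\end{equation}
By compactness again, there is a neighborhood $U$ of $0$ with $\|\varphi(u\cdot y)-\varphi(y)\|\leq1/3$ for all $u\in U$ and $y\in Y$. Set $d=4(r+1)$, and choose a symmetric neighborhood $V$ of $0$ such that every sum of $3d+2$ elements of $V$ lies in $U$. Write $g=v+g_1+\cdots+g_n$, where $v\in V$ and $jg_i\in V$ for all $i,j\in[n]$.

For $a\in\Z$, let $\bar a\in\{0,\ldots,n-1\}$ be its residue modulo $n$. Fix $y_0\in Y$, and for $x\in\Z^n$ define
$$\pi(x)=\sum_{i=1}^n\bar x_i\,g_i,\qquad \psi(x)=\frac1n\sum_{i=1}^n\bar x_i,\qquad f(x)=\big(\varphi(\pi(x)\cdot y_0),\,\psi(x)\big)\in\R^{r+1}.$$
Changing one coordinate of $x$ changes $\pi(x)$ by an element of $V$, and changes $\psi(x)$ by less than $1$. Theorem~\ref{main}(i) with $\ell=2$ provides $x\in\Z^n$ and a set $I$ with $|I|\leq d$ such that $\conv f(x+\Z^I)$ and $\conv f(x+\one+\Z^I)$ have a common point $(z,z')\in\R^r\times\R$.

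Both $\psi(x)$ and $\psi(x+\one)$ are within $d$ of $z'$. On the other hand, $\psi(x+\one)-\psi(x)=1-|J|$, where $J=\{i:\;\bar x_i=n-1\}$. Therefore $|J|\leq2d+1$. Since
$$\pi(x+\one)=\pi(x)+g-v-\sum_{i\in J}ng_i,$$
we obtain $\pi(x+\Z^I)\subseteq\pi(x)+U$ and $\pi(x+\one+\Z^I)\subseteq\pi(x)+g+U$. Put $y=\pi(x)\cdot y_0$. As balls are convex, $z$ is within $1/3$ of both $\varphi(y)$ and $\varphi(g\cdot y)$. This contradicts~\eqref{moved}.
\end{proof}

\begin{corollary}
For a real or complex topological vector space $E$, the following are equivalent: {\rm(a)} the additive group of $E$ is extremely amenable; {\rm(b)} it has no nontrivial continuous character; {\rm(c)} $E$ has no nonzero continuous linear functional.
\end{corollary}
\begin{proof}
The implications from (a) to (b) and from (b) to (c) are immediate. Assume (c), and let $V$ be a balanced neighborhood of $0$. The Hahn--Banach theorem gives $\conv V=E$. Thus the averages $(v_1+\cdots+v_n)/n$ of elements of $V$ are dense in $E$. Taking $g_i=v_i/n$ shows that these averages lie in $V^{\#}$, and so Theorem~\ref{amenable} applies.
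\end{proof}

The following immediate consequence of Theorem~\ref{amenable} includes the groups $L_0(\phi,H)$ above.

\begin{corollary}
An abelian topological group is extremely amenable if, for every neighborhood $V$ of $0$, the subgroups contained in $V$ generate a dense subgroup.
\end{corollary}

\subsection{\bf Plan}
Section~\ref{prelim} recalls the one topological fact that we need. In Section~\ref{tools}, we construct closed walks of prime length and prove two auxiliary lemmas. Theorems~\ref{main}--\ref{discrepancy} are proved in Section~\ref{proofs}.

\section{\bf Preliminaries}\label{prelim}
Let $p$ be a prime, and write $\Z_p=\Z/p\Z$ additively. The points of the join $\Z_p^{*(N+1)}$ are the formal convex combinations
$$\omega=\lambda_0a_0\oplus\cdots\oplus\lambda_Na_N,\qquad a_j\in\Z_p,\quad\lambda_j\geq0,\quad\sum_j\lambda_j=1,$$
where $a_j$ is disregarded if $\lambda_j=0$. An element $b\in\Z_p$ acts by adding $b$ to every $a_j$. For a free $\Z_p$-space $X$, the index $\ind_{\Z_p}(X)$ is the least $N$ for which there is a continuous equivariant map from $X$ to $\Z_p^{*(N+1)}$. Dold's theorem~\cite{Do,Ma} implies that $\ind_{\Z_p}(\Z_p^{*(N+1)})=N$. A free simplicial $\Z_p$-complex has index at most its dimension~\cite{Ma}. The following standard consequence goes back to B\'ar\'any, Shlosman, and Sz\H{u}cs~\cite{BSS}.

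\begin{alphtheorem}\label{BU}
Let $p$ be a prime, $r\geq1$, and $N=r(p-1)$. Every continuous map $\Phi:\Z_p^{*(N+1)}\to\R^r$ is constant on some orbit.
\end{alphtheorem}

Indeed, otherwise we could subtract the mean from $(\Phi(b\cdot\omega))_{b\in\Z_p}$ and normalize. This would be an equivariant map to the unit sphere of $\{y\in(\R^r)^{\Z_p}:\;\sum_by_b=0\}$, which is a free $\Z_p$-complex of dimension $N-1$.

\section{\bf Notations and Tools}\label{tools}
\subsection{\bf Closed Walks of Prime Length}
Let $\X=(\R^n)^{\Z}$ with the product topology, which is metrizable. We write an element as $\gamma=(\gamma_i(t))_{i\in[n],\,t\in\Z}$, and define the shift by $(\sigma\gamma)(t)=\gamma(t+1)$. Given a step $h>0$, call a pair $(i,t)$ a {\it reset} of $\gamma$ if $\gamma_i(t)\neq\gamma_i(t-1)+h$.

\begin{lemma}\label{walk}
Let $p$ be a prime, $h>0$, and let $F:\X\to\R^r$ be continuous. There is a $p$-periodic $\gamma\in\X$ such that $F(\sigma^t\gamma)$ does not depend on $t$, and $\gamma$ has at most $n+r(p-1)$ resets in $[n]\times[p]$.
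\end{lemma}
\begin{proof}
Let $N=r(p-1)$ and $\omega=\lambda_0a_0\oplus\cdots\oplus\lambda_Na_N$. As in necklace splitting~\cite{Alon}, cut $[0,n]$ into consecutive intervals $J_0,\ldots,J_N$ of lengths $n\lambda_0,\ldots,n\lambda_N$. Let $w_{ij}$ be the length of $J_j\cap[i-1,i]$. Then $\sum_jw_{ij}=1$ for each $i\in[n]$. The $N$ cuts and the integers $1,\ldots,n-1$ divide $[0,n]$ into at most $n+N$ intervals. Hence at most $n+N$ of the numbers $w_{ij}$ are nonzero.

Let $\langle a\rangle\in\{0,\ldots,p-1\}$ denote the residue of $a$ modulo $p$, and define
$$\gamma^{\omega}_i(t)=h\sum_{j=0}^Nw_{ij}\,\langle t+a_j\rangle.$$
The number $w_{ij}$ is continuous in $(\lambda_0,\ldots,\lambda_N)$ and vanishes if $\lambda_j=0$. So $\omega\mapsto\gamma^\omega$ is a well-defined continuous map from $\Z_p^{*(N+1)}$ to $\X$. Each $\gamma^\omega$ is $p$-periodic, and $\gamma^{b\cdot\omega}=\sigma^b\gamma^\omega$.

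We have $\langle t+a_j\rangle=\langle t-1+a_j\rangle+1$ unless $t\equiv-a_j\pmod p$. Thus $(i,t)$ can be a reset only if $t\equiv-a_j\pmod p$ for some $j$ with $w_{ij}>0$. This leaves at most $n+N$ resets in a period. Now apply Theorem~\ref{BU} to the map $\omega\mapsto F(\gamma^\omega)$.
\end{proof}

The point of the lemma is that the term $n$ is paid only once in a period, and so it is negligible for large $p$. For instance, if $p>n$, then at some time $t$ there are at most $r$ resets. The next lemma also controls the integer parts of the walk.

\begin{lemma}\label{window}
Let $\ell$ be a positive integer, let $p>2\ell n$ be a prime, and let $F:\X\to\R^r$ be continuous. There are $\gamma\in\X$, $x\in\Z^n$, and $I\subseteq[n]$ with $|I|\leq2\ell r$ such that $F(\sigma^t\gamma)$ does not depend on $t\in\Z$, and
\begin{equation}\label{regular}
x_i+t+\frac1p\ \leq\ \gamma_i(t)\ <\ x_i+t+1\qquad\mbox{for all } i\notin I\mbox{ and } t\in[\ell].
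\end{equation}
\end{lemma}
\begin{proof}
Take $\gamma$ from Lemma~\ref{walk} with $h=1+1/p$. Call $(i,t)$ {\it irregular} if it is a reset, or if the fractional part of $\gamma_i(t)$ is less than $1/p$.

Fix $i$. By periodicity, this coordinate has a reset in each period. Its resets therefore divide $\Z$ into runs of at most $p$ consecutive times, each beginning with a reset and containing no other. Along a run, the values $\gamma_i(t)$ modulo $1$ are distinct members of one coset of $\frac1p\Z/\Z$. At most one member of such a coset lies in $[0,1/p)$. Hence a run contains at most two irregular pairs.

Consequently, there are at most $2(n+r(p-1))$ irregular pairs in a period. By averaging, some $\ell$ consecutive times carry at most
$$\frac{2\ell\,(n+r(p-1))}{p}<2\ell r+1$$
of them. After shifting $\gamma$, we may assume that these times are $1,\ldots,\ell$. Let $I$ be the set of $i$ such that $(i,t)$ is irregular for some $t\in[\ell]$. Then $|I|\leq 2\ell r$. If $(i,t)$ is not irregular, then $\gamma_i(t-1)=\gamma_i(t)-1-1/p$, and so $\lfloor\gamma_i(t-1)\rfloor=\lfloor\gamma_i(t)\rfloor-1$. Thus \eqref{regular} holds with $x_i=\lfloor\gamma_i(1)\rfloor-1$.
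\end{proof}

\noindent{\bf Random rounding.}
For a fixed $p$, let $\xi_{i,t}$ be independent random variables, uniform on $[0,1/p]$, and put
$$\hat\gamma_i(t)=\lfloor\gamma_i(t)-\xi_{i,t}\rfloor.$$
We will use three properties of this rounding.
\begin{itemize}
\item The rounding of $\sigma\gamma$ has the same distribution as $\sigma\hat\gamma$.
\item If a real function $\Psi$ on $(\Z^n)^\Z$ depends on finitely many entries, then $\gamma\mapsto\E\,\Psi(\hat\gamma)$ is continuous. Indeed, the expectation is locally a finite sum, and each probability in it is continuous in $\gamma$.
\item If \eqref{regular} holds, then $\hat\gamma_i(t)=x_i+t$ for all $i\notin I$ and $t\in[\ell]$.
\end{itemize}

\subsection{\bf Histories in Kneser-Shift Graphs}
The following device is the recursive history construction of P\'alv\"olgyi~\cite{Pa}. We include the proof, which does not involve primality.

Let $c$ be a coloring of the vertices of $\KSh_q(n,k)$ with colors from $[r]$. Let $P_0=[r]$, regarded as an antichain, and let $P_j$ be the poset of all down-sets of $P_{j-1}$, ordered by inclusion. Put $c_0=c$. For $1\leq j\leq q-1$ and pairwise disjoint subsets $X_1,\ldots,X_j,A_{j+1},\ldots,A_{q-1}$ of $[n]$ with $|A_i|=k$, let
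$$c_j(X_1,\ldots,X_j;A_{j+1},\ldots,A_{q-1})\in P_j$$
be the down-set generated by the elements
$$c_{j-1}(X_1,\ldots,X_{j-1};A,A_{j+1},\ldots,A_{q-1}),\qquad A\in\binom{X_j}{k}.$$
By induction, $c_j$ is order-preserving in each $X_i$. Write $\tau=c_{q-1}$.

\begin{lemma}\label{history}
Let $X_1,\ldots,X_q\subseteq[n]$ be pairwise disjoint sets of size at least $k$. If $\tau(X_2,\ldots,X_q)=\tau(X_1,\ldots,X_{q-1})$, then $c$ is not a proper coloring.
\end{lemma}
\begin{proof}
For $j=q-1,q-2,\ldots,0$, we choose $A_{j+1}\in\binom{X_{j+1}}{k}$ so that
\begin{equation}\label{descent}
c_j(X_2,\ldots,X_{j+1};A_{j+2},\ldots,A_q)\ \leq\ c_j(X_1,\ldots,X_j;A_{j+1},\ldots,A_{q-1}).
\end{equation}
For $j=q-1$, this follows from the hypothesis, and $A_q$ may be chosen arbitrarily. Suppose that \eqref{descent} holds for some $j\geq1$. The down-set on the left contains $c_{j-1}(X_2,\ldots,X_j;A_{j+1},\ldots,A_q)$. So this element lies below a generator $c_{j-1}(X_1,\ldots,X_{j-1};A_j,\ldots,A_{q-1})$ of the down-set on the right, where $A_j\in\binom{X_j}{k}$. This is \eqref{descent} for $j-1$.

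Since $P_0$ is an antichain, the case $j=0$ says that $c(A_2,\ldots,A_q)=c(A_1,\ldots,A_{q-1})$. These two vertices are adjacent.
\end{proof}

\section{\bf Proofs of Theorems~\ref{main}--\ref{discrepancy}}\label{proofs}

\noindent{\bf Proof of Theorem~\ref{main}: Part (i).}
Fix a prime $p>2\ell n$, and apply Lemma~\ref{window} to $F(\gamma)=\E f(\hat\gamma(0))$. For the resulting $\gamma$, the point $\E f(\hat\gamma(t))$ does not depend on $t$. For each $t\in[\ell]$, we always have $\hat\gamma(t)\in x+t\one+\Z^I$. Hence this point belongs to all $\ell$ convex hulls.

\smallskip
\noindent{\bf Part (ii).}
Let $c$ be a coloring of $G$ with $r$ colors, where $4(r-1)\leq d$. We must find $u,v$ of the same color with $v-u\in g+B_d$. This is trivial for $r=1$. For $r\geq2$, identify the colors with the vertices of a simplex in $\R^{r-1}$. Write $g=(g_1,\ldots,g_n)$ and put $f(x)=c(x_1g_1,\ldots,x_ng_n)$.

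By Part (i) with $\ell=2$, there are $x$ and $I$ with $|I|\leq d$ such that the faces $\conv f(x+\one+\Z^I)$ and $\conv f(x+2\one+\Z^I)$ intersect. They therefore share a vertex. So $f(y)=f(y')$ for some $y,y'$ with $y'-y\in\one+\Z^I$. The elements $u=(y_ig_i)_{i\in[n]}$ and $v=(y'_ig_i)_{i\in[n]}$ are as required.\hfill$\square$

\medskip
\noindent{\bf Proof of Theorem~\ref{translates}.}
The scheme of adding finite pieces of approximate Hamming balls one at a time is that of K\v{r}\'{\i}\v{z}~\cite{Kr} and Griesmer~\cite{Gr}. The new input is Theorem~\ref{main}(ii).

Fix $0<\delta<1/2$. Call a finite set $S\subseteq\Z$ {\it avoidable} if there are $q\geq1$ and $D\subseteq\Z_q$ with $|D|>\delta q$ such that $D\cap(D+s)=\varnothing$ for all $s\in S$. For example, $\{1\}$ is avoidable.

\smallskip
\noindent{\bf Claim.} Let $S\neq\varnothing$ be avoidable, $m\in\Z$, and $r\geq1$. Then there is an avoidable set $S'\supseteq S$ with $\chi(\Z,(S'+m)\setminus\{0\})>r$.

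\smallskip
\noindent{\bf Proof of Claim.}
Let $q$ and $D$ witness that $S$ is avoidable. Put $d=4r$ and $e(t)=e^{2\pi it}$. Choose $0<\eta<1$ with $(1-\eta)|D|>\delta q$, and consider the closed cone
$$K=\bigcup_{a\in D}\left\{\rho\, e\!\left(\frac{a+t}{q}\right):\;\rho\geq0,\ 0\leq t\leq1-\eta\right\}\subseteq\mathbb{C}.$$
For $s\in S$, the cones $K$ and $e(s/q)K$ meet only at $0$. Hence there is an $R>0$ such that
\begin{equation}\label{far}
{\rm dist}(e(s/q)z,K)>2d+1\qquad\mbox{whenever } s\in S,\ z\in K,\mbox{ and } |z|>R.
\end{equation}
For $u\in\T^n$, let $Z(u)=\sum_{j=1}^ne(u_j)$. Define the open set
$$U=\{u\in\T^n:\; Z(u)\in{\rm int}\,K\mbox{ and } |Z(u)|>R\}.$$
Under Haar measure, the distribution of $Z$ is rotation invariant. So $U$ has measure $(1-\eta)\frac{|D|}{q}\Pr(|Z|>R)$. By the central limit theorem, we can fix $n$ so large that this exceeds $\delta$.

Let $\theta=(1/q,\ldots,1/q)\in\T^n$, and put
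$$B=\Big\{v\in\T^n:\;\sum_{j=1}^n|e(v_j)-1|<2d+1\Big\},\qquad W=\bigcup_{s\in S}(s\theta+B).$$
The set $B$ is open and contains $B_d$. For $u\in\T^n$ and $v\in B$, we have
$$|Z(u+s\theta+v)-e(s/q)Z(u)|<2d+1.$$
In view of~\eqref{far}, it follows that $(U+W)\cap U=\varnothing$.

Choose $\alpha\in\T^n$ with $1,\alpha_1,\ldots,\alpha_n$ rationally independent, and so close to $\theta$ that $s\alpha\in W$ for all $s\in S$. Define
$$Q=\{a\in\Z:\; a\alpha\in W\},\qquad A=\{a\in\Z:\; a\alpha\in U\}.$$
Then $S\subseteq Q$ and $(A-A)\cap Q=\varnothing$. By Weyl's equidistribution theorem, $\liminf_{L\to\infty}|A\cap[L]|/L>\delta$.

Every nonempty finite $S'\subseteq Q$ is avoidable. To see this, let $q'=L+\max_{s\in S'}|s|$, and let $D'$ be the image of $A\cap[L]$ in $\Z_{q'}$. If $a,b\in A\cap[L]$ and $s\in S'$, then $0<|b-a-s|<q'$. Thus $D'\cap(D'+s)=\varnothing$. Also $|D'|>\delta q'$ when $L$ is large.

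Next we show that $\chi(\Z,(Q+m)\setminus\{0\})>r$. Consider any $r$-coloring of $\Z$. Give each $u\in\T^n$ a color $c$ such that every neighborhood of $u$ contains $a\alpha$ for infinitely many integers $a$ of color $c$. This is possible by equidistribution. Fix $s\in S$ and put $g=s\theta+m\alpha$. By Theorem~\ref{main}(ii), there are $u,v\in\T^n$ of the same color, not necessarily distinct, with $v-u\in g+B_d\subseteq g+B$. Since $B$ is open, there are distinct integers $a,b$ of the same color with $(b-a)\alpha\in g+B$. Then $(b-a-m)\alpha\in W$, that is, $b-a\in Q+m$.

By the de Bruijn--Erd\H{o}s compactness theorem, some finite $S''\subseteq Q$ already satisfies $\chi(\Z,(S''+m)\setminus\{0\})>r$. The set $S'=S\cup S''$ proves the claim.\hfill$\square$

\smallskip
Enumerate all pairs $(m,r)$ and apply the claim repeatedly. This gives avoidable sets $\{1\}=S_0\subseteq S_1\subseteq\cdots$ whose union $S$ satisfies $\chi(\Z,(S+m)\setminus\{0\})=\infty$ for every $m\in\Z$.

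Let $D_j\subseteq\Z_{q_j}$ witness that $S_j$ is avoidable, and regard its indicator as a periodic point of $\{0,1\}^\Z$. Let $\mu_j$ be the uniform measure on the orbit of this point under the shift $T$. For the clopen set $E=\{y:\; y_0=1\}$, we have $\mu_j(E)>\delta$, and $\mu_j(E\cap T^{-s}E)=0$ for all $s\in S_j$. Any weak$^*$ limit point $\mu$ of the sequence $(\mu_j)$ is a $T$-invariant probability measure with $\mu(E)\geq\delta$ and $\mu(E\cap T^{-s}E)=0$ for all $s\in S$.\hfill$\square$

\medskip
\noindent{\bf Proof of Theorem~\ref{shift}.}
Let $M=|P_{q-2}|+1$ and $C=4qM$. These numbers depend only on $q$ and $r$. Suppose that $n\geq qk+C$, and let $c$ be any $r$-coloring of the vertices of $\KSh_q(n,k)$.

For $\gamma\in\X$ and $t\in\Z$, define
$$X_t(\gamma)=\left\{i\in[n]:\;\gamma_i(t)\in q\Z+(0,1),\mbox{ and }\gamma_i(s)\notin q\Z+[0,1]\mbox{ for } t-q<s<t\right\}.$$
Any $q$ consecutive sets $X_t(\gamma)$ are pairwise disjoint, and $X_t(\sigma\gamma)=X_{t+1}(\gamma)$. The condition $i\in X_t(\gamma)$ is open in $\gamma$. Since $\tau$ is order-preserving, the following $M$ subsets of $\X$ are open:
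$$\{\gamma:\;|X_0(\gamma)|\geq k\}\qquad\mbox{and}\qquad\{\gamma:\; v\in\tau(X_1(\gamma),\ldots,X_{q-1}(\gamma))\}\quad(v\in P_{q-2}).$$
As $\X$ is metrizable, each of them is the set on which some continuous function is positive. Let these functions be the coordinates of $F:\X\to\R^M$.

Apply Lemma~\ref{window} with $\ell=2q$, and write $X_t=X_t(\gamma)$ for the resulting $\gamma$. We have $|I|\leq C$, and each of the $M$ open sets contains either all shifts of $\gamma$ or none. In particular,
$$\tau(X_1,\ldots,X_{q-1})=\tau(X_2,\ldots,X_q),$$
and the condition $|X_t|\geq k$ holds either for all $t$ or for none.

Let $i\notin I$, and let $t\in\{q+1,\ldots,2q\}$ be such that $q$ divides $x_i+t$. By~\eqref{regular}, we have $i\in X_t$. Thus $X_{q+1},\ldots,X_{2q}$ cover at least $n-C\geq qk$ elements, and one of them has size at least $k$. Hence $|X_t|\geq k$ for all $t$. By Lemma~\ref{history}, the coloring $c$ is not proper.\hfill$\square$

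\medskip
\noindent{\bf Proof of Theorem~\ref{discrepancy}.}
Fix a prime $p>4qn$. For $\gamma\in\X$ and $t\in\Z$, consider the random set
$$Y_t=\left\{i\in[n]:\; q\mid\hat\gamma_i(t),\mbox{ and } q\nmid\hat\gamma_i(s)\mbox{ for } t-q<s<t\right\}.$$
Any $q$ consecutive sets $Y_t$ are pairwise disjoint. Put
$$\rho_{it}=\Pr(i\in Y_t),\qquad u_t=\sum_{i=1}^n\min\{\rho_{it},1-\rho_{it}\}.$$
Apply Lemma~\ref{window} with $\ell=2q$ to the continuous map
$$F(\gamma)=\big(\E f_1(Y_0),\ldots,\E f_r(Y_0),u_0\big)\in\R^{r+1}.$$
For the resulting $\gamma$, the numbers $z_j=\E f_j(Y_t)$ and $u=u_t$ do not depend on $t$, and $|I|\leq4q(r+1)$.

From now on, let $t$ range over $\{q+1,\ldots,2q\}$. By disjointness, $\sum_t\rho_{it}\leq1$ for every $i$. If $i\notin I$, then one of these $q$ probabilities equals $1$ and the others vanish. Therefore $qu=\sum_tu_t\leq|I|$, and so $u\leq4(r+1)$.

The sets $A'_t=\{i:\;\rho_{it}>1/2\}$ are pairwise disjoint and cover $[n]\setminus I$. Moreover,
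$$|f_j(A'_t)-z_j|\leq\E\,|A'_t\triangle Y_t|=u\leq4(r+1).$$
At most $4q(r+1)$ elements remain uncovered. Distribute them among the $q$ sets so that each set receives at most $4(r+1)$. On every part of the resulting partition, the value of $f_j$ is within $8(r+1)$ of $z_j$. The theorem follows.\hfill$\square$

\end{document}
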